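\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Droplet localization for the XXZ spin chain\\ in a Bernoulli field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study the XXZ spin chain with anisotropy $\Delta>1$ in a bounded,
nonnegative i.i.d.\ magnetic field whose distribution may be singular, for
example Bernoulli. If the maximum of the field is at least $1-1/\Delta$, we
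prove exponential localization throughout the droplet spectrum, uniformly in
the length of the chain and the number of particles. For weaker fields the
same holds in all but finitely many particle number sectors. The proof counts
eigenvalue crossings and needs no Wegner estimate.
\end{abstract}

\medskip

{\it Running title:} XXZ chain in a Bernoulli field

\section{Introduction}

We study the spin-$\frac12$ XXZ chain in its Ising phase, subject to an
i.i.d.\ random magnetic field in the $z$-direction. The down spins behave as
hard core particles with an attractive interaction. At low energies, in the
so-called droplet spectrum, they bind into a single cluster, which may be
arbitrarily large \cite{NS}. We assume no regularity of the distribution of
the field. The basic example is a field with two values. It describes a binary
alloy, and it also arises in translation invariant systems where each spin is
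coupled to a conserved auxiliary spin \cite{PVC,AES}.

Our main result is the exponential decay of the averaged eigenfunction
correlator in the droplet spectrum, summed over all particle numbers. This
bound is known as droplet localization. It holds for every anisotropy
$\Delta>1$, provided that the field is not deterministic and that its maximum
$\lambda$ is at least $1-1/\Delta$. For arbitrarily small $\lambda$ we obtain
the same bound for the sum over all sufficiently large particle numbers.

Droplet localization was proved by Elgart, Klein and Stolz \cite{EKS1}, and a
closely related result is due to Beaud and Warzel \cite{BW}. Its dynamical
consequences were developed in \cite{EKS2}. Elgart and Klein \cite{EK1,EK2}
later treated any fixed energy interval. All these works require the field to
have a bounded density. They use the fractional moment method, whose a priori
estimate comes from averaging over the field at one or two sites. They also
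need a large parameter. For instance, \cite{EKS1} assumes that
$\lambda\sqrt{\Delta-1}\,\min\{1,\Delta-1\}$ exceeds a large constant. For a
Bernoulli field this averaging is not available, and strong coupling does not
remove the resonances. Indeed, at $\lambda=\infty$ the chain breaks into
finite pieces, and each of their energy levels occurs with positive density.

For one particle, Bernoulli potentials were treated on $\Z$ by Carmona, Klein
and Martinelli \cite{CKM}, see also \cite{JZ,GZ}. These proofs use products of
independent transfer matrices of fixed size. The interacting chain has no such
description, since a droplet can virtually split into pieces that are
arbitrarily far apart. In higher dimensions, localization near the spectral
edge was proved by Bourgain and Kenig \cite{BK} in the continuum, and on the
lattice in \cite{DS,LZ,LLZ}. The lattice proofs use that changing one random
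variable is a rank one perturbation. In the spin chain this rank is unbounded.
Multi-particle methods \cite{AW,CS} give bounds that deteriorate with the
number of particles, and the work \cite{Ek} on Bernoulli potentials also keeps
this number fixed.

Our method attaches to each interval of the chain an integer, its crossing
number. It counts the eigenvalues whose position relative to a given energy is
not yet decided by the field in the interval. We show that enlarging the
interval across two suitable sites reduces the expected crossing number by a
factor $3/4$, whatever the rank of the perturbation. It follows that the chain
can be cut into many intervals with crossing number zero, and eigenfunctions
decay from one such interval to the next.

Several ingredients have precedents. Sites with an undecided potential are the
free sites of \cite{BK}, and we produce them by a Bernoulli decomposition as
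in \cite{AGKW}. Imbrie \cite{I} reduces the number of resonant eigenvalues
step by step for one particle with discrete disorder. The deletion procedure
in Section~\ref{sec:chain} is akin to the pivoting method of Gou\"ezel
\cite{G}. Testing one region at the eigenvalues of an independent region is a
standard device \cite{DK,JZ}, and Lemma~\ref{lem:CT} is a version of the
Combes--Thomas bounds of \cite{EKS1,BW}.

\section{Model and Main Results}

Fix $\Delta>1$ and set
$$
g:=1-\frac1\Delta,\qquad \tau:=\frac1{2\Delta}.
$$
Let $\sigma_i^x,\sigma_i^y,\sigma_i^z$ be the Pauli matrices at the site $i$,
and let $\NN_i=\frac12(1-\sigma_i^z)$. On a finite interval $\Lambda\subset\Z$
the Hamiltonian is
\begin{align*}
H_\Lambda=&\sum_{\{i,i+1\}\subset\Lambda}\Big[\frac14(1-\sigma_i^z\sigma_{i+1}^z)
-\frac1{4\Delta}(\sigma_i^x\sigma_{i+1}^x+\sigma_i^y\sigma_{i+1}^y)\Big]\\
&+\frac12(\NN_{\min\Lambda}+\NN_{\max\Lambda})+\sum_{i\in\Lambda}\omega_i\NN_i .
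\end{align*}
The boundary term corresponds to up spins outside $\Lambda$. On the field we
make the following assumption.

\bigskip
\noindent
{\bf Assumption A($\boldsymbol\lambda$).} The variables $\omega_i$, $i\in\Z$,
are independent with a common distribution $\mu$. The support of $\mu$ is
contained in $[0,\lambda]$, and it contains $\lambda$ and at least one other
point.

\bigskip

The number $N$ of down spins is conserved. We identify the $N$-particle sector
with $\ell^2(\XX)$, where $\XX$ is the set of $N$-element subsets of
$\Lambda$, and we denote its standard basis by $e_X$. Two configurations are
{\it neighbors} if they differ by moving one particle to an adjacent empty
site. Let $A$ be the corresponding adjacency operator, let $W(X)$ be the
number of maximal intervals in $X$, and let $V(X)=\sum_{i\in X}\omega_i$. The
restriction of $H_\Lambda$ to this sector is
$$
H_{\Lambda,N}=H_0+V,\qquad H_0=W-\tau A .
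$$
Since $X$ has at most $2W(X)$ neighbors, we have $A\le 2W$ and hence
\be\label{lower}
H_0\ge gW .
\ee
Thus configurations with two or more clusters are classically forbidden below
the energy $2g$. The interval $[g,2g)$ is called the {\it droplet spectrum}.
If $0\in{\rm supp}\,\mu$ and $\Delta>2$, then every sector $N\ge1$ of the
infinite chain has spectrum there. Indeed, a single cluster on a stretch of
almost vanishing field has energy close to $1<2g$.

Let $P_E$ be the eigenprojections of $H_{\Lambda,N}$. Given an energy $E_*$,
the eigenfunction correlator is
$$
Q_{\Lambda,N}(i,j):=\sum_{E\le E_*}\|\NN_iP_E\|_2\,\|\NN_jP_E\|_2 ,
$$
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The eigenvalues need not be
simple. We set $Q_{\Lambda,N}=0$ if $N>|\Lambda|$.

\begin{theorem}\label{thm:main}
Let $\Delta>1$ and let Assumption {\bf A($\boldsymbol\lambda$)} hold. Let
$N_0\ge2$ be an integer and let
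\be\label{range}
E_*<g+\min\{g,(N_0-1)\lambda\}.
\ee
Then there are constants $C,m>0$, depending only on $\Delta$, $\mu$, $N_0$ and
$E_*$, such that for all finite intervals $\Lambda$ and all $i,j\in\Lambda$,
\be\label{main}
\E\Big[Q_{\Lambda,1}(i,j)+\sum_{N\ge N_0}Q_{\Lambda,N}(i,j)\Big]\le Ce^{-m|i-j|}.
\ee
In particular, if $\lambda\ge1-1/\Delta$, then for every $E_*<2g$,
\be\label{droplet}
\E\sum_{N\ge1}Q_{\Lambda,N}(i,j)\le Ce^{-m|i-j|}.
\ee
\end{theorem}

\noindent
{\bf Remark.} For simple spectrum, \eqref{droplet} is the bound of
\cite[Theorem 2.1]{EKS1}. In general it gives the trace norm estimate
\be\label{dyn}
\E\sup_f\|\NN_if(H_\Lambda)\NN_j\|_1\le Ce^{-m|i-j|},
\ee
where the supremum is over all functions with $|f|\le1$ that vanish above
$E_*$. This includes the time evolution in the droplet spectrum.

\bigskip
\noindent
{\bf Remark.} If $\lambda<g$, then \eqref{droplet} and \eqref{dyn} still hold
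for $E_*<g+\lambda$. In the rest of the droplet spectrum, the theorem covers
$N=1$ and $N\ge1+g/\lambda$. We do not treat the finitely many remaining
sectors at those energies, nor energies above the droplet spectrum. The
restriction on $N$ enters through the existence of barriers, see
\eqref{heavy}.

\bigskip

We now turn to the infinite chain. Let $H_{\Z,N}=W-\tau A+V$ act on square
summable functions of the $N$-element subsets of $\Z$, and let
$H_\Z=\bigoplus_{N\ge0}H_{\Z,N}$.

\begin{theorem}\label{thm:pp}
Let $\Delta>1$, let Assumption {\bf A($\boldsymbol\lambda$)} hold, and let
$E_*<g+\min\{g,\lambda\}$. Almost surely, $H_\Z$ has pure point spectrum in
$[0,E_*]$, and the corresponding spectral subspace is spanned by eigenvectors
$\psi$ for which $\|\NN_j\psi\|$ decays exponentially in $|j|$.
\end{theorem}

\section{Proof of localization: Theorems \ref{thm:main} and \ref{thm:pp}}

We may assume $E_*\ge g$. By \eqref{range} we can fix $\lambda_*$ and then
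$\kappa\in(0,1/3)$ such that
$$
E_*-g<\lambda_*<\min\{g,(N_0-1)\lambda\},\qquad 3\kappa=g+\lambda_*-E_* .
$$
The letters $C,c$ denote positive constants that depend only on
$\Delta,\mu,N_0,E_*$. We abbreviate $H=H_{\Lambda,N}$.

A {\it droplet} is a configuration of the form $D_x=\{x-N+1,\dots,x\}$. We
call it {\it light} if $V(D_x)<\lambda_*$, and {\it heavy} otherwise. Then
\be\label{forbidden}
gW(X)+V(X)\ge E_*+3\kappa\qquad\mbox{unless $X$ is a light droplet.}
\ee
Let $\Pi_r$ be the projection onto the configurations with $\max X=r$.

The key estimate says that no eigenfunction is appreciable near two distant
sites. It is proved in Section~\ref{sec:prop}.

\begin{proposition}\label{prop:key}
There are $c>0$ and $L_0$ with the following property. Let $i,j\in\Lambda$
with $L:=j-i\ge L_0$, and let $N=1$ or $N_0\le N\le L$. With probability at
least $1-e^{-cL}$, for every eigenvalue $E\le E_*$ of $H$ there is a
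$z\in\{i,j\}$ such that all eigenfunctions $\psi$ with eigenvalue $E$ satisfy
\be\label{key}
\|\Pi_r\psi\|^2\le e^{-cL}\,Y(\psi)\quad\mbox{for }|r-z|\le\frac L{200},
\qquad Y(\psi):=\sum_{|s-i|\le L^3}\|\Pi_s\psi\|^2 .
\ee
\end{proposition}

To sum over eigenvalues and sectors we use a deterministic bound.

\begin{lemma}\label{lem:CT}
Let $\xi=\log(1+\kappa)$. If $H\psi=E\psi$ with $E\le E_*$, then
\begin{align*}
\|\Pi_r\psi\|^2&\le C\sum_{D_x\ {\rm light}}e^{-\xi|r-x|}|\psi(D_x)|^2,\\
\|\NN_z\psi\|^2&\le CN\sum_{D_x\ {\rm light}}e^{-\xi\,\dist(z,D_x)}|\psi(D_x)|^2 .
\end{align*}
\end{lemma}

\noindent
{\bf Proof.} Let $\Gamma$ be the projection onto the light droplets and
$\widehat H=H+\lambda_*\Gamma$. By \eqref{lower} and \eqref{forbidden},
$\widehat H-E\ge3\kappa$, and $\psi=\lambda_*(\widehat H-E)^{-1}\Gamma\psi$.
Let $\rho(X)$ be either $\max X$ or $\min X$. Each configuration has at most
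two neighbors with a different value of $\rho$. Hence conjugation by
$e^{\pm\xi\rho}$ changes $\widehat H$ by at most $2\tau(e^\xi-1)\le\kappa$ in
norm, and
$$
\big\|e^{\pm\xi(\rho-\rho(D_x))}(\widehat H-E)^{-1}e_{D_x}\big\|\le\frac1{2\kappa}.
$$
If $z\in X$, then $\min X\le z\le\max X$. Therefore applying $\Pi_r$ or
$\NN_z$ to $(\widehat H-E)^{-1}e_{D_x}$ gives a vector of norm at most
$Ce^{-\xi|r-x|}$ or $Ce^{-\xi\,\dist(z,D_x)}$, respectively. We sum over $x$
and use the Schwarz inequality together with
$\sum_xe^{-\xi\,\dist(z,D_x)}\le CN$. \qed

\noindent
{\bf Proof of Theorem \ref{thm:main}.} Let $\psi$ run through an orthonormal
eigenbasis of $H$ for the energies $E\le E_*$, and set
$T_z=\sum_\psi\|\NN_z\psi\|^2$. We have $\sum_\psi|\psi(D_x)|^2\le1$ and
$$
\PP(D_x\mbox{ is light})\le e^{\lambda_*}(\E e^{-\omega_0})^N\le Ce^{-cN}.
$$
Lemma~\ref{lem:CT} therefore gives
\be\label{traces}
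\sum_\psi\|\Pi_r\psi\|^2\le C,\qquad T_z\le CN^2,\qquad \E T_z\le CN^2e^{-cN}.
\ee
Moreover $Q_{\Lambda,N}(i,j)\le\frac12(T_i+T_j)$. Let $L=j-i\ge0$. By
\eqref{traces}, the sum over all sectors has bounded expectation, and the
sectors $N>L/400$ contribute at most $Ce^{-cL}$.

It remains to consider $L\ge L_0$ and the sectors $N\le L/400$ that occur in
\eqref{main}. The complement of the event of Proposition~\ref{prop:key}
contributes at most $CN^2e^{-cL}$. On that event, let $T_z'$ be the part of
$T_z$ that comes from the eigenvalues assigned to $z$. We use \eqref{key} and
$|\psi(D_x)|\le\|\Pi_x\psi\|$ for $|x-z|\le L/200$, and
$\dist(z,D_x)\ge|x-z|-N$ for the other $x$. Since
$\sum_\psi Y(\psi)\le CL^3$, Lemma~\ref{lem:CT} yields
$$
T'_z\le CN\big(L^4e^{-cL}+e^{-\xi L/400}\big).
$$
Hence $Q_{\Lambda,N}(i,j)\le(T_i'T_j)^{1/2}+(T_iT_j')^{1/2}\le Ce^{-cL}$.
Summing over $N$ proves \eqref{main}, and \eqref{droplet} is the case
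$N_0=2$. \qed

\noindent
{\bf Proof of Theorem \ref{thm:pp}.} We use \eqref{dyn} with a slightly larger
energy in place of $E_*$. Take a continuous function $f$ allowed there, with
$f=1$ on $[0,E_*]$, and set
$$
F_{ij}=\sup_{t\in\R}\big\|\NN_je^{-{\rm i}tH_{\Z,N}}f(H_{\Z,N})\NN_i\big\| .
$$
The operators $H_{\Lambda,N}$ are compressions of the bounded operator
$H_{\Z,N}$ and converge to it strongly. By Fatou's lemma,
$\E F_{ij}\le Ce^{-m|i-j|}$. So almost surely $\sum_je^{m|j|/2}F_{ij}<\infty$
for all $i$ and $N$.

Let $X$ be a configuration and $i\in X$. Only finitely many configurations lie
in $[-R,R]$, and the projection onto the others is bounded by
$\sum_{|j|>R}\NN_j$. Hence the orbit of $f(H_{\Z,N})e_X$ under the time
evolution is precompact. By the RAGE theorem this vector lies in the pure
point subspace. For $E\le E_*$, the projection of $e_X$ onto the eigenspace of
$E$ is the time average of $e^{{\rm i}t(E-H_{\Z,N})}f(H_{\Z,N})e_X$. Its image
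under $\NN_j$ thus has norm at most $F_{ij}$. These projections, together with
the vacuum, span the spectral subspace. \qed

\section{Proof of Proposition \ref{prop:key}}\label{sec:prop}

From now on $N\ge N_0$, except at the end of this section, where we treat
$N=1$. An energy $E$ is called {\it admissible} if $E\le E_*+\kappa$. For a
self-adjoint matrix $T$, let $\nu_E(T)$ be the number of its eigenvalues below
$E$, counted with multiplicity.

We first define the crossing number. Let $S\subset\Z$ be a finite interval,
not necessarily contained in $\Lambda$. Let $\chi_S$ be the indicator function
of $\{X\in\XX: X\not\subset S\}$, and put
$$
U_S(X):=\begin{cases}\max\{V(X\cap S),\lambda_*\}&\mbox{if $X$ is a droplet and $X\not\subset S$,}\\
V(X\cap S)&\mbox{otherwise.}\end{cases}
$$
Let $H_S^-:=H_0+U_S-\kappa\chi_S$ on $\ell^2(\XX)$, and let $H_S^+$ be its
compression to the configurations $X\subset S$. Both operators depend only on
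the field in $S$. The {\it crossing number} of $S$ is
$$
k_E(S):=\nu_E(H_S^-)-\nu_E(H_S^+).
$$
As in \eqref{forbidden}, we have
\be\label{forbiddenS}
gW+U_S-\kappa\chi_S\ge E_*+2\kappa\qquad\mbox{except at the light droplets contained in $S$.}
\ee
By \eqref{lower} and the min-max principle, $H_S^\pm$ have at most $|S|$
eigenvalues below $E_*+2\kappa$. In particular $0\le k_E(S)\le|S|$ for
admissible $E$.

Next we single out the randomness to be used. Fix $v$ and $\zeta>0$ such that
$[0,v]$ and $[v+\zeta,\lambda]$ both have positive $\mu$-measure. Let
$h\ge\max\{N_0,4/\kappa\}$ be an integer, to be fixed in
Section~\ref{sec:contr}. Set $\ell=2h+1$ and partition $\Z$ into the
{\it cells} $I_p=[p\ell-h,p\ell+h]$, $p\in\Z$.

Consider the following way of sampling the field in a cell, with all draws
independent. At each site other than the center, draw from $\mu$ conditioned
on $[\lambda_*/(N_0-1),\lambda]$. For the center, draw a {\it low} value from
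$\mu$ conditioned on $[0,v]$ and a {\it high} value from $\mu$ conditioned on
$[v+\zeta,\lambda]$, and choose between them with a fair coin. The resulting
law $\mu_{\rm sp}$ has a bounded density with respect to $\mu^{\otimes\ell}$.
Hence
$$
\mu^{\otimes\ell}=\varrho\,\mu_{\rm sp}+(1-\varrho)\,\mu_{\rm ord}
$$
for some $\varrho\in(0,1)$ and some probability measure $\mu_{\rm ord}$. We may
thus generate the field by declaring each cell independently {\it special}
with probability $\varrho$ and {\it ordinary} otherwise, and sampling it
accordingly. The {\it background} consists of all these data except the coins.
Given the background, the coins are independent and fair.

Among $N_0$ consecutive sites there is at most one center. Therefore, for all
values of the coins,
\be\label{heavy}
\mbox{a droplet that has $N_0$ consecutive sites in special cells is heavy.}
\ee

We will group the cells into {\it blocks} of $b$ sites each and select certain
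cells as {\it gates}, at most one in each block. For two gates $I_p,I_q$ with
$p<q$, the {\it segment} $S(p,q)$ is the set of sites strictly between $I_p$
and $I_q$. Let $K$ be a finite interval of blocks, $|K|$ the number of its
blocks, and $n\ge1$ an integer. We call $K$ {\it $n$-regular} if, for each
$n'\ge n$, any $n'$ consecutive blocks of $K$ contain at least $0.99\,n'$
gates. An {\it $(E,n)$-chain} in $K$ is a sequence of gates $p_0<\dots<p_R$ in
$K$ such that
\begin{itemize}
\item[(i)] $k_E(S(p_t,p_{t+1}))=0$ for $0\le t<R$;
\item[(ii)] any $n$ consecutive blocks of $K$ contain at least $3n/4$ of these
gates.
\end{itemize}
The next lemma produces such chains. Its proof is given in
Section~\ref{sec:chain}.

\begin{lemma}\label{lem:chain}
The block length $b$ and the gates can be chosen, independently of $\Lambda$
and $N$, so that the following holds.
\begin{itemize}
\item[(a)] The gate of a block is determined by the types of the cells in that
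block, and it exists with probability at least $0.999$. A gate and its two
adjacent cells are special and lie in the same block.
\item[(b)] If $K$ is $n$-regular and $E$ is admissible, then, given the
background, the probability that $K$ has no $(E,n)$-chain is at most
$2|K|e^{-n}$.
\end{itemize}
\end{lemma}

A vanishing crossing number controls eigenfunctions in the following way. For
a vector $\psi$ and a gate $I_p$, set
$$
y_p^\pm:=\sum_{r=0}^h\|\Pi_{p\ell\pm r}\psi\|^2 .
$$
For gates $p<q$, let $\vartheta_{pq}(r)$ equal $1$ on $[p\ell,q\ell]$, vanish
outside $(p\ell-h,q\ell+h)$, and be linear on the two intervals in between. We
regard it as the operator of multiplication by $\vartheta_{pq}(\max X)$.

\begin{lemma}\label{lem:glue}
Let $S=S(p,q)$ be a segment with $k_E(S)=0$, and suppose that $E$ has distance
at least $\eta>0$ from the spectra of $H_S^\pm$. If $H\psi=E'\psi$ and
$\phi=\vartheta_{pq}\psi$, then
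\be\label{glue}
y_p^++y_q^-+\frac\eta\kappa\|\phi\|^2\le\frac18\big(y_p^-+y_q^+\big)
+\frac{2(E'-E)^2}{\kappa\eta}\|\phi\|^2 .
\ee
\end{lemma}

\noindent
{\bf Proof.} Let $\widetilde H$ be obtained from $H$ by raising $V$ to
$\lambda_*$ on the light droplets that are not contained in $S$. Put
$M=\kappa\chi_S+\eta$, and let $|t|<1$. Then $\widetilde H+tM\ge H_S^--|t|\eta$,
and the compression of $\widetilde H+tM$ to the configurations $X\subset S$ is
$H_S^++t\eta$. Let $\nu=\nu_E(H_S^-)=\nu_E(H_S^+)$. By the min-max principle,
the first $\nu$ eigenvalues of $\widetilde H+tM$ are below $E$ and all the
others are above $E$. Hence $M^{-1/2}(\widetilde H-E)M^{-1/2}$ has no
eigenvalue in $(-1,1)$, and so
\be\label{Mbound}
\|M^{1/2}\phi\|\le\|M^{-1/2}(\widetilde H-E)\phi\| .
\ee

A droplet in the support of $\vartheta_{pq}$ that is not contained in $S$
meets $I_p$ or $I_q$. It is heavy by \eqref{heavy}, because the cells adjacent
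to a gate are special. Thus $\widetilde H\phi=H\phi$, and
$$
(\widetilde H-E)\phi=[H,\vartheta_{pq}]\psi+(E'-E)\phi .
$$
The commutator has norm at most $2\tau/h\le1/h$. It connects only
configurations with $\max X$ in $[p\ell-h,p\ell]$ or in $[q\ell,q\ell+h]$.
Since $\chi_S(X)=1$ whenever $\max X\in I_p\cup I_q$, the bound \eqref{Mbound}
gives
$$
\kappa(y_p^++y_q^-)+\eta\|\phi\|^2\le\frac2{\kappa h^2}(y_p^-+y_q^+)
+\frac{2(E'-E)^2}\eta\|\phi\|^2 .
$$
We divide by $\kappa$ and use $h\ge4/\kappa$. \qed

We will iterate \eqref{glue} by means of an elementary fact. If nonnegative
numbers $u_t$ and $F$ satisfy $u_t\le\frac18(u_{t-1}+u_{t+1})+F$ for
$|t-t_0|<d$, then
\be\label{iterate}
u_{t_0}\le4^{-d}\max_{|t-t_0|\le d}u_t+2F .
\ee

\bigskip
\noindent
{\bf Proof of Proposition \ref{prop:key} for $N\ge N_0$.} Throughout, $L$ is
large. Set $n=\lfloor L/(100b)\rfloor$ and $\delta_0=\exp(-L^{3/2})$. For
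$z\in\{i,j\}$, let $J_z$ consist of the blocks at most $20n$ blocks away from
the block of $z$. Let $K$ consist of the blocks at most $L^2$ blocks away from
the block of $i$. Let $K_i$ be the part of $K$ to the left of $J_j$, and $K_j$
the part of $K$ to the right of $J_i$. Then $J_z\subset K_z$, and
$K_i\cap K_j$ has more than $n$ blocks. By Lemma~\ref{lem:chain}(a) and
Hoeffding's inequality, $K$ is $n$-regular with probability at least
$1-e^{-cL}$. We fix such a background.

For an interval $J$ of blocks, let $\Sigma(J)$ consist of the multiples of
$\kappa$ in $[0,2]$ and of the eigenvalues below $E_*+2\kappa$ of all
operators $H_S^\pm$, where $S$ is a segment between two gates in $J$. There
are at most $CL^4$ segments in $K$, each of length at most $CL^2$. Hence
$|\Sigma(K)|\le L^7$.

Let $\BB_z$ be the set of admissible energies $E$ for which $K_z$ has no
$(E,n)$-chain. The sets $\BB_i$ and $\Sigma(J_j)$ depend on disjoint sets of
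coins, and so do $\BB_j$ and $\Sigma(J_i)$. We apply Lemma~\ref{lem:chain}(b),
Fubini's theorem, Markov's inequality and a union bound. They show that, with
probability at least $1-e^{-cL}$, the Lebesgue measure satisfies
\be\label{density}
\big|\BB_z\cap[E_1-\eta,E_1+\eta]\big|\le\frac\eta{100}
\ee
whenever $\{z,z'\}=\{i,j\}$, $E_1\in\Sigma(J_{z'})$, and $\eta\in[\delta_0,1]$
is a power of $2$. The rest of the argument is deterministic.

Let $H\psi=E\psi$ with $E\le E_*$. Write $Y=Y(\psi)$ and set
$$
\delta:=\max\big\{\dist(E,\Sigma(J_i)),\ \dist(E,\Sigma(J_j)),\ \delta_0\big\}\le\kappa .
$$
We use \eqref{density} with $\frac32\delta\le\eta<3\delta$. It shows that
$\BB_i\cup\BB_j$ covers at most a fraction $6/100$ of
$[E-\delta/2,E+\delta/2]$. This interval therefore contains an admissible
energy $\widetilde E$ with
$$
\widetilde E\notin\BB_i\cup\BB_j,\qquad\dist(\widetilde E,\Sigma(K))\ge\delta L^{-8}.
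$$
Take $(\widetilde E,n)$-chains in $K_i$ and in $K_j$. By (ii) they have a
common gate in $K_i\cap K_j$. We follow the first chain up to this gate and
the second one afterwards, and denote the resulting gates by $p_0<\dots<p_R$.
At least $L^2/2$ of them lie to the left of $J_i$, and at least $L^2/2$ lie to
the right of $J_j$. Put
$$
u_t:=y^+_{p_t}+y^-_{p_{t+1}},\qquad\phi_t:=\vartheta_{p_tp_{t+1}}\psi .
$$
Both $u_t$ and $\|\phi_t\|^2$ are at most $Y$. Lemma~\ref{lem:glue} at the
energy $\widetilde E$, with $\eta=\delta L^{-8}$, gives
$$
u_t\le\frac18(u_{t-1}+u_{t+1})+CL^8\delta Y,\qquad0<t<R-1 .
$$
We apply \eqref{iterate} with $d=\lfloor L^2/3\rfloor$. Since
$4^{-d}\le\delta_0$, we obtain, for $z\in\{i,j\}$,
\be\label{apriori}
u_t\le L^9\delta Y\qquad\mbox{if the gates $p_t$ and $p_{t+1}$ lie in $J_z$.}
\ee
The factor $\delta$ in this bound takes the place of a Wegner estimate. Note
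that a site $r$ with $|r-z|\le L/200$ is at most $n$ blocks away from the
block of $z$. There are two cases.

\bigskip
\noindent
\underline{Case 1:} $\delta=\dist(E,\Sigma(J_z))$ for some $z\in\{i,j\}$.

\medskip

Suppose that $p_t$ and $p_{t+1}$ lie in $J_z$, and let $S=S(p_t,p_{t+1})$.
Then $H_S^\pm$ have no eigenvalue in $(E-\delta,E+\delta)$, so
$k_E(S)=k_{\widetilde E}(S)=0$. Lemma~\ref{lem:glue} at the energy $E$, with
$\eta=\delta$, now gives
\be\label{homog}
u_t+\frac\delta\kappa\|\phi_t\|^2\le\frac18(u_{t-1}+u_{t+1}).
\ee
Given $r$ with $|r-z|\le L/200$, choose $t_0$ with
$p_{t_0}\ell\le r\le p_{t_0+1}\ell$. By (ii), both \eqref{apriori} and
\eqref{homog} apply to all $t$ with $|t-t_0|\le n+1$. So \eqref{iterate} with
$F=0$ yields $u_{t_0\pm1}\le4^{-n}L^9\delta Y$. Using \eqref{homog} once more,
we find
$$
\|\Pi_r\psi\|^2\le\|\phi_{t_0}\|^2\le4^{-n}L^9Y\le e^{-cL}Y .
$$

\noindent
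\underline{Case 2:} $\delta=\delta_0$.

\medskip

We take $z=i$. By (ii) there is a gate $p=p_t$ that lies between $n+1$ and
$2n$ blocks to the right of the block of $i$. By \eqref{apriori},
$$
\|\Pi_{p\ell}\psi\|^2+\|\Pi_{p\ell+1}\psi\|^2\le L^9\delta_0Y .
$$
For $r<j$ the operator $\Pi_{r+1}A\Pi_r$ moves the last particle one step to
the right, so it is isometric on the range of $\Pi_r$. We apply $\Pi_{r+1}$ to
the eigenvalue equation and use $\|H-E\|\le CN\le CL$. This gives
$$
\|\Pi_r\psi\|\le CL\big(\|\Pi_{r+1}\psi\|+\|\Pi_{r+2}\psi\|\big).
$$
After at most $L$ steps we obtain, for $|r-i|\le L/200$,
$$
\|\Pi_r\psi\|^2\le(CL)^{2L}L^9\delta_0Y\le e^{-L}Y .
$$
In both cases the choice of $z$ depends only on $E$. \qed

\noindent
{\bf Proof of Proposition \ref{prop:key} for $N=1$.} This sector is the one
dimensional Anderson model, and the claim follows from known estimates. For an
interval $J$, let $\Theta_J(E)=\det(\tau^{-1}(H_{J,1}-E))$, with
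$\Theta_\emptyset=1$. The Lyapunov exponent $\mathcal L(E)$ is continuous and
positive \cite{CKM}, so it is at least some $\mathcal L_0>0$ on $[0,2]$. For
each $\epsilon>0$ there is a $c_\epsilon>0$ such that
\be\label{LDT}
\PP\Big(\big|\log|\Theta_J(E)|-\mathcal L(E)|J|\big|\ge\epsilon|J|\Big)\le e^{-c_\epsilon|J|}
\ee
for all sufficiently long $J$, uniformly in $E\in[0,2]$. See \cite{T} and
\cite[Section 2]{JZ}.

For $z\in\{i,j\}$, write $\Lambda\cap[z-L/4,z+L/4]=[x,y]$ and let
$|r-z|\le L/200$. By Cramer's rule, an eigenfunction $\psi$ with eigenvalue
$E$, extended by zero, satisfies
\be\label{cramer}
|\Theta_{[x,y]}|\,|\psi(r)|\le|\Theta_{[r+1,y]}|\,|\psi(x-1)|+|\Theta_{[x,r-1]}|\,|\psi(y+1)| .
\ee
We drop the first term on the right if $x-1\notin\Lambda$, and the second if
$y+1\notin\Lambda$. At least one term remains, and the interval in each
remaining term is shorter than $[x,y]$ by more than $L/5$. Let $\BB_z$ be the
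set of $E\in[0,2]$ for which, for some $r$, a remaining determinant has
modulus at least $e^{-\mathcal L_0L/10}|\Theta_{[x,y]}(E)|$.

We use \eqref{LDT} with a small $\epsilon$ for intervals longer than
$\epsilon L$, and the bound $|\Theta_J|\le C^{|J|}$ for shorter ones. This
gives $\PP(E\in\BB_z)\le e^{-cL}$ for each $E$. Being defined by polynomial
inequalities, $\BB_z$ is a union of at most $L^3$ closed intervals. If $\BB_i$
and $\BB_j$ intersect, then one of them contains an endpoint of an interval of
the other. The two sets are independent, so this has probability at most
$4L^3e^{-cL}$. Otherwise each eigenvalue lies outside one of them, and
\eqref{cramer} gives \eqref{key}. \qed

\section{Proof of the chain lemma: Lemma \ref{lem:chain}}\label{sec:chain}

We fix an admissible energy and drop it from the notation. Let $S\subset S'$
be intervals, and let $d$ be the number of light droplets contained in $S'$
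but not in $S$. At every configuration other than these droplets we have
$U_{S'}-\kappa\chi_{S'}\ge U_S-\kappa\chi_S$. Moreover $H_S^+$ is a
compression of $H_{S'}^+$. The min-max principle gives
\be\label{mono}
\nu(H_{S'}^-)\le\nu(H_S^-)+d,\qquad\nu(H_{S'}^+)\ge\nu(H_S^+).
\ee
Each of these $d$ droplets has its last site to the right of $S$ or its first
site to the left of $S$. Consequently
\be\label{grow}
k(S')\le k(S)+d\le k(S)+|S'\setminus S| .
\ee
This growth is offset by the following lemma, which is proved in
Section~\ref{sec:contr}.

\begin{lemma}\label{lem:contr}
Let $h$ be sufficiently large, depending only on $N_0$, $\kappa$ and $\zeta$.
Let $I_p,I_q$ be special cells with $p<q$, and set
$$
S=[p\ell-h,q\ell+h],\qquad S^\circ=[p\ell+1,q\ell-1].
$$
Fix the background and all coins except those of $I_p$ and $I_q$. Then the
average of $k(S)$ over these two coins is at most $\frac34k(S^\circ)$.
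\end{lemma}

We now define the gates. Fix $\epsilon_0>0$ and then an integer $s_0\ge1$ such
that
\be\label{constants}
3e^2(2\epsilon_0)^{1/10}\le e^{-1},\qquad
4\ell\sum_{s\ge1}\Big(\frac34\Big)^s(s+1-s_0)_+\le\frac{\epsilon_0}2 .
\ee
Starting from a special cell, number the special cells on one side of it by
$1,2,\dots$, the starting cell having number $0$. The $s$-th {\it gap} on that
side is the number of ordinary cells between the cells numbered $s-1$ and $s$.
Given an integer $w\ge2$, a special cell is called {\it sheltered} if on both
sides the $s$-th gap is at most $(s-s_0)_+$ for $1\le s\le w$. This property
depends only on the types of the cells at most $w^2$ cells away. A given cell
is sheltered with probability at least
$$
\varrho\prod_{s\ge1}\big(1-(1-\varrho)^{(s-s_0)_++1}\big)^2>0,
$$
a bound that does not depend on $w$.

A block consists of $w$ consecutive groups of $2w^2+1$ cells, so that
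$b=w(2w^2+1)\ell$. Its gate is the first sheltered cell among the middle cells
of these groups, if there is one. We fix $w$ so large that the gate exists
with probability at least $0.999$ and
\be\label{wchoice}
3b\,(3/4)^{w-1}\le\epsilon_0/2 .
\ee
Then part (a) of Lemma~\ref{lem:chain} holds. For the rest of this section we
condition on the background.

An {\it arc} $\gamma$ is a pair of gates $p<q$. Its length $|\gamma|$ is the
distance between their blocks, measured in blocks. We write
$k(\gamma)=k(S(p,q))$ and call $\gamma$ {\it resonant} if $k(\gamma)\ge1$. A
family of arcs is {\it noncrossing} if all their endpoints are distinct and
any two arcs are either nested or disjoint.

\begin{lemma}\label{lem:arcs}
Let $\mathcal F$ be a noncrossing family of arcs within $n'$ consecutive
blocks. The probability that all arcs of $\mathcal F$ are resonant is at most
$e^{2n'}(2\epsilon_0)^{|\mathcal F|}$.
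\end{lemma}

\noindent
{\bf Proof.} The {\it children} of $\gamma\in\mathcal F$ are the maximal arcs
of $\mathcal F$ strictly inside $\gamma$. Let $\gamma'$ be a longest child and
put $a_\gamma=|\gamma|-|\gamma'|\ge1$. If there is no child, we set
$|\gamma'|=k(\gamma')=0$.

Let $\gamma=(p,q)$. For $1\le s\le w$, let $S_s$ be the interval that begins
with the $s$-th special cell to the right of $I_p$ and ends with the $s$-th
special cell to the left of $I_q$. Then $S_1=S(p,q)$. For $s<w$ we claim that
\be\label{gapbound}
k(S_s^\circ)\le k(S_{s+1})+4\ell(s+1-s_0)_+ .
\ee
Indeed, a droplet contained in $S_s^\circ$ but not in $S_{s+1}$ ends in the
right part of $S_s^\circ\setminus S_{s+1}$ or begins in its left part. If the
$(s+1)$-th gap on that side vanishes, then the droplet is heavy by
\eqref{heavy}. Otherwise that part has at most $2\ell(s+1-s_0)_+$ sites. So
\eqref{gapbound} follows from \eqref{grow}.

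Let $\E_\gamma$ be the average over the coins of the end cells of
$S_1,\dots,S_{w-1}$. These cells lie in the blocks of $I_p$ and $I_q$. Their
coins affect neither $k(S_w)$ nor any arc strictly inside $\gamma$. Combining
Lemma~\ref{lem:contr} with \eqref{gapbound} for $s=1,\dots,w-1$ and using
\eqref{constants}, we get
$$
\E_\gamma k(\gamma)\le(3/4)^{w-1}k(S_w)+\epsilon_0/2 .
$$
The interval $S_w$ has at most $(|\gamma|+1)b$ sites. If $\gamma$ has a child,
then $S_w$ contains the segment of $\gamma'$, which has at least
$(|\gamma'|-1)b$ sites. Thus $k(S_w)\le k(\gamma')+3ba_\gamma$, by
\eqref{grow} if there is a child and by $k(S_w)\le|S_w|$ otherwise. With
\eqref{wchoice} this yields
\be\label{onestep}
\E_\gamma k(\gamma)\le\epsilon_0\big(k(\gamma')+a_\gamma\big).
\ee

Let $Z_\gamma$ equal $k(\gamma)$ if all arcs of $\mathcal F$ strictly inside
$\gamma$ are resonant, and $0$ otherwise. Since $k+a\le2ak$ for $k,a\ge1$, the
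bound \eqref{onestep} implies
$$
\E_\gamma Z_\gamma\le2\epsilon_0a_\gamma\prod_{\beta\ {\rm child\ of}\ \gamma}Z_\beta .
$$
Disjoint arcs depend on disjoint sets of coins. By induction,
\be\label{product}
\PP(\mbox{all arcs of $\mathcal F$ are resonant})
\le\prod_{\gamma\ {\rm maximal}}\E Z_\gamma
\le(2\epsilon_0)^{|\mathcal F|}\prod_{\gamma\in\mathcal F}a_\gamma .
\ee

It remains to bound the last product. For $t\ge1$, let $f_t(\gamma)$ be the
number of arcs $\beta\in\mathcal F$ inside $\gamma$, including $\gamma$, with
$a_\beta\ge t$. It vanishes if $|\gamma|<t$. We show by induction that
$f_t(\gamma)\le2|\gamma|/t-1$ if $|\gamma|\ge t$. Consider the children of
length at least $t$. If there is none, then $f_t(\gamma)\le1$. If there are at
least two, then $f_t(\gamma)\le1+(2|\gamma|/t-2)$. If there is exactly one, it
is $\gamma'$, and $f_t(\gamma)\le a_\gamma/t+2|\gamma'|/t-1$. In each case the
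bound follows. Hence at most $2n'/t$ arcs of $\mathcal F$ have $a_\gamma\ge t$,
and
$$
\sum_{\gamma\in\mathcal F}\log a_\gamma
=\int_1^\infty\#\{\gamma:a_\gamma\ge t\}\,\frac{{\rm d}t}t\le2n' .
$$
Together with \eqref{product} this proves the lemma. \qed

\noindent
{\bf Proof of Lemma \ref{lem:chain}(b).} Start with the list of all gates in
$K$. As long as two consecutive gates of the list form a resonant arc, delete
both gates of the leftmost such arc. The surviving gates satisfy (i). The
deleted arcs are resonant and form a noncrossing family, and every gate inside
a deleted arc is itself deleted.

Suppose that (ii) fails, so that some interval $B\subset K$ of $n$ blocks has
fewer than $3n/4$ surviving gates. Let $B'$ be the union of $B$ with those
intervals of blocks that are spanned by a deleted arc and meet $B$. It is an
interval of $n'\ge n$ blocks. Every deleted arc with an endpoint in $B'$ lies
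in $B'$, and no gate in $B'\setminus B$ survives. Since $K$ is $n$-regular, at
least $0.99\,n'-3n/4\ge0.24\,n'$ gates of $B'$ have been deleted. So $B'$
carries a noncrossing family of at least $n'/10$ resonant arcs.

A noncrossing family is determined by saying, for each block, whether it
contains a left endpoint, a right endpoint, or neither. There are thus at most
$3^{n'}$ such families in $B'$. By Lemma~\ref{lem:arcs} and
\eqref{constants}, the probability that (ii) fails is at most
$$
|K|\sum_{n'\ge n}3^{n'}e^{2n'}(2\epsilon_0)^{n'/10}\le2|K|e^{-n}.
$$
\qed

\section{Proof of the contraction lemma: Lemma \ref{lem:contr}}\label{sec:contr}

We write $H^\pm_{\rm lo}$ and $k_{\rm lo}$ for $H_S^\pm$ and $k(S)$ when both
coins select the low value. Similarly we write $H^\pm_{\rm hi}$ and
$k_{\rm hi}$ when both select the high value. The idea is that raising the
field at the two centers outweighs everything that can happen outside $S$. The
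precise statement is as follows.

\begin{proposition}\label{prop:sep}
If $h$ is sufficiently large, depending only on $N_0$, $\kappa$ and $\zeta$,
then
$$
\nu(H^-_{\rm hi})\le\nu(H^+_{\rm lo}).
$$
\end{proposition}

\noindent
{\bf Proof.} For a configuration $X$, put
$$
\rho(X):=\max\{\max X-q\ell,\ p\ell-\min X\}.
$$
Then $X\subset S^\circ$ if and only if $\rho(X)<0$, and $X\subset S$ if and
only if $\rho(X)\le h$. If $\rho(X)=0$, then $X$ contains one of the two
centers. By \eqref{heavy} and $h\ge N_0$,
\be\label{nolight}
\mbox{every droplet with $0\le\rho\le h$ is heavy, for all values of the coins.}
\ee
The values of $\rho$ at neighbors differ by at most one, and each
configuration has at most four neighbors with a different value of $\rho$.

We use an IMS partition of unity whose angle grows geometrically. Let
$\epsilon=\sqrt\kappa/2$ and $\alpha_1=\frac\pi2(1+\epsilon)^{-h}$. We choose
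$h$ so large that $\alpha_1^2\le\epsilon^2\zeta$. Define functions $\alpha$
and $f$ on $\XX$ by
$$
\alpha=\begin{cases}0&\mbox{if }\rho\le0,\\
\alpha_1(1+\epsilon)^{\rho-1}&\mbox{if }1\le\rho\le h,\\
\pi/2&\mbox{if }\rho>h,\end{cases}
\qquad
f=\begin{cases}0&\mbox{if }\rho<0,\\
\alpha_1/\epsilon&\mbox{if }\rho=0,\\
\epsilon\alpha&\mbox{if }\rho\ge1.\end{cases}
$$
For neighbors $X,X'$ we then have $(\alpha(X)-\alpha(X'))^2\le f(X)f(X')$.
Since $\alpha\le\frac\pi2\sin\alpha$, we also have
\be\label{fbound}
f^2\le\zeta\,{\bf 1}_{\rho=0}+\kappa\sin^2\alpha .
\ee

Let $\mathfrak q$ and $\mathfrak q_{\rm lo}$ be the quadratic forms of
$H^-_{\rm hi}-E$ and $H^+_{\rm lo}-E$. Given $\psi\in\ell^2(\XX)$, put
$\psi_1=\psi\cos\alpha$ and $\psi_2=\psi\sin\alpha$. Summing over unordered
pairs of neighbors with $\rho(X)\ne\rho(X')$, we find
\begin{align}
\mathfrak q(\psi_1)+\mathfrak q(\psi_2)-\mathfrak q(\psi)
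&=2\tau\sum_{\{X,X'\}}\big(1-\cos(\alpha(X)-\alpha(X'))\big)\,
{\rm Re}\,\overline{\psi(X)}\psi(X')\nonumber\\
&\le\frac14\sum_{\{X,X'\}}\big(|f\psi|^2(X)+|f\psi|^2(X')\big)\le\|f\psi\|^2 .
\label{IMS}
\end{align}
The vector $\psi_1$ is supported on the configurations $X\subset S$, and it
equals $\psi$ where $\rho=0$. The high values exceed the low values by at
least $\zeta$. Hence
$$
\mathfrak q(\psi_1)\ge\mathfrak q_{\rm lo}(\psi_1)+\zeta\|{\bf 1}_{\rho=0}\psi\|^2 .
$$
The vector $\psi_2$ is supported where $\rho\ge1$. By \eqref{lower},
\eqref{forbiddenS}, \eqref{nolight} and $E\le E_*+\kappa$, we have
$\mathfrak q(\psi_2)\ge\kappa\|\psi_2\|^2$. Inserting these two bounds into
\eqref{IMS} and using \eqref{fbound}, we obtain
$$
\mathfrak q_{\rm lo}(\psi_1)\le\mathfrak q(\psi).
$$
If $\mathfrak q$ is negative definite on a subspace, then $\psi\mapsto\psi_1$
is therefore injective on that subspace, and $\mathfrak q_{\rm lo}$ is
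negative definite on its image. The claim follows from the min-max principle.
\qed

\noindent
{\bf Proof of Lemma \ref{lem:contr}.} The operators $H^\pm_{S^\circ}$ do not
depend on the two coins. By \eqref{nolight}, the bounds \eqref{mono} hold for
the pair $S^\circ\subset S$ with $d=0$. In particular $k(S)\le k(S^\circ)$ for
each of the four outcomes. Moreover, by Proposition~\ref{prop:sep},
\begin{align*}
k_{\rm lo}+k_{\rm hi}
&=\nu(H^-_{\rm lo})-\nu(H^+_{\rm lo})+\nu(H^-_{\rm hi})-\nu(H^+_{\rm hi})\\
&\le\nu(H^-_{\rm lo})-\nu(H^+_{\rm hi})
\le\nu(H^-_{S^\circ})-\nu(H^+_{S^\circ})=k(S^\circ).
\end{align*}
The sum of $k(S)$ over the four outcomes is thus at most $3k(S^\circ)$. \qed

\end{document}
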